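\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\topic}[1]{\refstepcounter{thm}\medskip\noindent{\bf\thethm. #1.}}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\tsr}{\operatorname{tsr}}
\newcommand{\xrr}{\operatorname{xrr}}
\newcommand{\prim}{\operatorname{prim}}
\newcommand{\topdim}{\operatorname{top\,dim}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bM}{\mathbb M}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{\bf On Real and Stable Ranks for Extensions and Type $I$ $C^*$--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

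\begin{abstract}
Let $I$ be any ideal of any $C^*$--algebra $A$. We prove that the real rank of $A$ is the larger of the real ranks of $I$ and $A/I$ whenever these are different, and that it exceeds them by at most one when they are equal. Examples show that the increase by one occurs in every dimension, for real rank and also for stable rank. There is no increase in real rank if $I$ is type $I$. We also extend L. G. Brown's calculation of the ranks of $CCR$ algebras of finite topological dimension to type $I$ algebras, and we show that the multiplier algebra of a $\sigma$--unital stable algebra has real rank at most two.
\end{abstract}

\section{Introduction.}

The stable rank $\tsr(A)$ of Rieffel [Ri] and the real rank $\RR(A)$ of Brown and Pedersen [BP1] are non--commutative versions of covering dimension. Neither rank increases on passing to a closed two--sided ideal $I$ or to the quotient $A/I$ ([Ri], [H]). This paper is about recovering the rank of $A$ from the ranks of $I$ and $A/I$.

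Our starting point is the work of Brown [Br]. He calculated both ranks for $CCR$ algebras of finite topological dimension, and he proved the formula
\begin{equation}
\RR(A)=\max(\RR(I),\RR(A/I))
\end{equation}
in three situations [Br, Theorems 3.6, 3.11, 3.12]. In the first $A$ is $CCR$. In the second all irreducible representations of $I$ are finite dimensional. In the third they are all infinite dimensional, and $I$ is a separable algebra of generalized continuous trace and finite topological dimension. He also showed that $\RR(A)\le\max(1,\RR(A/I))$ for separable stable ideals with the corona factorization property and an approximate identity of projections [Br, Corollary 3.15].

Formula (1) can fail, for $K$--theoretic reasons, when $\RR(I)=\RR(A/I)=0$. Thiel [T2] treated several more classes of ideals and obtained what appears to be the best general estimate,
\[\RR(A)\le \RR(I)+\RR(A/I)+1.\]
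He pointed out that it was unknown which values in the resulting range can occur. We prove that for every extension
\begin{equation}
\begin{aligned}
\RR(A)&\le\max(\RR(I),\ \RR(A/I)+1),\quad\text{and}\\
\RR(A)&\le\max(\RR(I)+1,\ \RR(A/I)).
\end{aligned}
\end{equation}
Thus (1) holds, with no hypothesis on the algebras, unless $\RR(I)=\RR(A/I)=n<\infty$, and in that case $\RR(A)$ is $n$ or $n+1$. Both values occur for every $n$, so this determines all possible triples of real ranks.

For stable rank the analogue of the first inequality in (2) is [Ri, Corollary 4.12]. Brown observed in [Br, \S1] that he knew no extension with $\tsr(A)>\max(\tsr(I),\tsr(A/I))>1$, and we have not found one in the later literature. Our examples provide one for each value of the maximum.

The inequalities (2) are Theorem \ref{main}, and the examples are in Section 4. Theorem \ref{typeI} says that (1) holds for every type $I$ ideal. It contains the real rank parts of the three theorems of Brown mentioned above. Theorem \ref{formula} calculates the ranks of type $I$ algebras of finite topological dimension, except that it does not distinguish stable rank one from two. Beyond the $CCR$ case there were upper estimates [T1, \S5] and calculations for special classes, such as the $C^*$--algebras of exponential Lie groups [BB]. Corollary \ref{stable} removes every hypothesis but stability from the real rank part of [Br, Corollary 3.15], and Proposition \ref{mult} answers the weaker form of Question 2 in [Br, 3.16].

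Several devices are borrowed. Moving an element $a$ into the ideal by subtracting $r^*ar$, with $r\in 1+I$, comes from the proof of [T2, Theorem 2.4]. Proposition \ref{first} is a self--adjoint version of the row operations used by Vaserstein [Va] for the stable rank of rings. The examples use Villadsen's method [Vi] of twisting point evaluations by line bundles so that an Euler class survives.

\section{Preliminaries.}

\topic{Definitions}\label{defs}
Let $A$ be unital. A tuple $a=(a_0,\dots,a_n)$ in $A$ is regarded as a column. It is \textit{unimodular} if its entries generate $A$ as a left ideal, or equivalently if $a^*a=\sum a_j^*a_j$ is invertible. This fails exactly when the entries have a common non--zero null vector in some unital representation, which can be taken irreducible. The set of unimodular tuples is open. It is preserved by left multiplication by an invertible matrix and by the congruences $(a_j)\mapsto(g^*a_jg)$, $g$ invertible.

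To treat the two ranks together, we say that \textit{admissible} means ``with self--adjoint entries'' in the real rank case and imposes no condition in the stable rank case. Density of the unimodular tuples among the admissible $(n+1)$--tuples is then the definition of $\RR(A)\le n$, respectively of $\tsr(A)\le n+1$. The ranks of a non--unital algebra are those of its unitization, and the zero algebra has real rank $0$ and stable rank $1$.

Adjoining an identity to $A$ does not change the ranks of $I$, $A$, or $A/I$. So in proofs about extensions we always take $A$ unital, and we put $I^+=I+\bC1$. This algebra has the same ranks as $I$.

\topic{Approximation Within a Coset}\label{coset}
An admissible tuple $a$ is \textit{$I$--approximable} if it is a limit of admissible unimodular tuples congruent to $a$ modulo $I$. The pair $(A,I)$ has \textit{property} $(P_n)$ if every admissible $(n+1)$--tuple which is unimodular modulo $I$ is $I$--approximable. Since small perturbations lift from $A/I$ to $A$, property $(P_n)$ and $\RR(A/I)\le n$ imply $\RR(A)\le n$. Likewise, in the stable rank case, $(P_n)$ and $\tsr(A/I)\le n+1$ imply $\tsr(A)\le n+1$.

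For real rank and $A=M(I)$ this is Thiel's property $(\Lambda_n)$, [T2, Definition 3.1]. His extension real rank $\xrr(I)$ is the least $n$ such that $(\Lambda_m)$ holds for all $m\ge n$.

\topic{Type $I$ Algebras}\label{known}
A type $I$ algebra $A$ has a composition series with continuous trace quotients [D, 4.5.5]. Its topological dimension $\topdim(A)$, introduced in [BP2], is the supremum of the covering dimensions of the locally closed compact Hausdorff subsets of $\prim(A)$. The irreducible representations of dimension at most $k$ form a closed subset of $\prim(A)$. Those of dimension exactly $k$ form the spectrum of a $k$--homogeneous subquotient, whose topological dimension we call $d_k(A)$, with $d_k(A)=0$ if there are none. Neither $\topdim$ nor $d_k$ increases on passing to a subquotient. Put
\[\rho(A)=\sup_k\Big\lceil\frac{d_k(A)}{2k-1}\Big\rceil,\qquad
\sigma(A)=\sup_k\Big\lceil\frac{2k-1+d_k(A)}{2k}\Big\rceil.\]
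The following known results are needed only for Theorems \ref{tsrext} and \ref{formula}.
\begin{itemize}
\item[(a)] If all irreducible representations of $A$ are finite dimensional, then $\RR(A)=\rho(A)$ and $\tsr(A)=\sigma(A)$ [Br, Theorem 3.9].
\item[(b)] If $A$ is $CCR$ and $\topdim(A)<\infty$, then $\RR(A)\le\max(1,\rho(A))$ [Br, Theorem 3.10].
\item[(c)] If $I$ is an ideal of an arbitrary $A$ and all irreducible representations of $I$ are finite dimensional, then $\tsr(A)=\max(\tsr(I),\tsr(A/I))$ [Br, Theorem 3.11].
\item[(d)] A type $I$ algebra has real rank zero if and only if it has topological dimension zero [BP2, Proposition 5.1].
\end{itemize}

Suppose that $I$ is a continuous trace ideal of a unital algebra $A$. For $x\in\prim(I)$ let $\pi_x$ be the corresponding irreducible representation, extended to $A$. For $y\in I$ the function $x\mapsto\|\pi_x(y)\|$ is continuous and vanishes at infinity. If $K\subset\prim(I)$ is compact, $A_K$ and $I_K$ denote the quotients of $A$ and $I$ by $\{y\in I:\pi_x(y)=0\text{ for all }x\in K\}$. We use the same letter for an element of $A$ and its image in $A_K$.

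We end this section with three elementary lemmas.

\begin{lemma}\label{pivot}
Let $a=(a_0,\dots,a_n)$ be a self--adjoint tuple in a unital algebra $A$.
\begin{itemize}
\item[(i)] If $a$ is unimodular modulo $I$, there is a row $L=(L_0,\dots,L_n)$ such that $1-La\in I$ and $L_0$ is invertible in $A$.
\item[(ii)] If $a$ is unimodular, it is the zeroth column of an invertible matrix.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $k\in I_+$ with $a^*a+k$ invertible. Then $T=a^*a+k-ia_0$ is invertible, since its real part is positive and invertible. For $L=T^{-1}(a_0-i,a_1,\dots,a_n)$ we have $La=1-T^{-1}k$.

(ii) Apply (i) with $I=0$. Replacing the zeroth row of the identity matrix by $L$ gives an invertible triangular matrix, which carries $a$ to $(1,a_1,\dots,a_n)$. Elementary row operations carry this to $(1,0,\dots,0)$.
\end{proof}

\begin{lemma}\label{series}
Let $\{J_\alpha:\alpha\le\beta\}$ be a composition series for an ideal $I$ of a unital algebra $A$. If each pair $(A/J_\alpha,J_{\alpha+1}/J_\alpha)$ has $(P_n)$, then so does $(A,I)$.
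\end{lemma}

\begin{proof}
We show by induction that $(A,J_\alpha)$ has $(P_n)$; compare [T2, Lemma 4.1]. A tuple which is unimodular modulo $J_{\alpha+1}$ becomes unimodular modulo $J_\alpha$ after an arbitrarily small admissible perturbation from $J_{\alpha+1}$. If $\lambda$ is a limit ordinal, a tuple which is unimodular modulo $J_\lambda$ is already unimodular modulo some $J_\alpha$ with $\alpha<\lambda$.
\end{proof}

\begin{lemma}\label{local}
Let $I$ be a continuous trace ideal of a unital algebra $A$, and let $a$ be an admissible $(n+1)$--tuple which is unimodular modulo $I$.
\begin{itemize}
\item[(i)] Each $x\in\prim(I)$ has a compact neighborhood $K$ for which there are $c>0$ and a projection $p\in I_K$ such that, in $A_K$ and with $q=1-p$,
\[qa^*aq\ge cq\qquad\text{and}\qquad\|ap\|^2\le c/(2n+2).\]
\item[(ii)] Suppose each $x\in\prim(I)$ has a compact neighborhood $K$ such that all admissible tuples in $A_K$ sufficiently near $a$ are $I_K$--approximable. Then $a$ is $I$--approximable.
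\end{itemize}
\end{lemma}

\begin{proof}
Choose $\gamma>0$ and $k\in I_+$ with $a^*a+k\ge\gamma$.

(i) Since $\pi_x(k)$ is compact, there is $c\in(0,\gamma/2)$ such that $\pi_x(a^*a)$ has no spectrum in $(0,2c)$. Let $f$ be a continuous function which vanishes outside $(0,2c)$ and equals $1$ on $[c/(2n+2),c]$. Then $f(a^*a)$ is in $I$ and vanishes at $x$. So its norm in $I_K$ is less than $1$ for a suitable $K$, and the spectrum of $a^*a$ in $A_K$ misses $[c/(2n+2),c]$. Let $p$ be the spectral projection for $[0,c/(2n+2)]$.

(ii) The set $C=\{x:\|\pi_x(k)\|\ge\gamma/2\}$ is compact, so it is covered by finitely many of the given neighborhoods, $K_1,\dots,K_m$. Perturb $a$ successively by admissible tuples from $I$ to make it unimodular in $A_{K_1},\dots,A_{K_m}$. Each perturbation can be taken so small that the earlier steps are not undone and the hypothesis still applies to the later ones. In every irreducible representation of $A$ other than the $\pi_x$ with $x\in C$, the column $a$ is bounded below by $(\gamma/2)^{1/2}$. If the total perturbation is smaller than this, the final tuple is unimodular.
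\end{proof}

\section{Main Results.}

Until Lemma \ref{tsrlemma} we are in the real rank case.

\begin{prop}\label{first}
If $n\ge1$, $\RR(I)\le n$, and $\RR(A/I)\le n-1$, then $\RR(A)\le n$.
\end{prop}

\begin{proof}
Let $a=(a_0,\dots,a_n)$ be self--adjoint. After a small perturbation $(a_1,\dots,a_n)$ is unimodular modulo $I$, say $\sum_1^n y_ja_j\in1+I$. For a self--adjoint $(n+1)$--tuple $x$ put $\lambda(x)=\sum_1^ny_jx_j$ and
\begin{align*}
\Phi(x)&=\big(x_0+\lambda(x)^*(1-a_0)\lambda(x),\ x_1,\dots,x_n\big),\\
\Psi(x)&=\big(x_0,\ x_1-x_0a_1x_0,\dots,\ x_n-x_0a_nx_0\big).
\end{align*}
These are homeomorphisms of $(A_\sa)^{n+1}$, whose inverses are obtained by changing the sign of the added terms. They do not change the left ideal generated by a tuple. Now $\Psi\Phi(a)$ is congruent to $(1,0,\dots,0)$ modulo $I$. So it has entries in $I^+$ and is a limit of self--adjoint unimodular tuples. The same is therefore true of $a$.
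\end{proof}

The next lemma is the main step toward the second inequality of (2). It uses only the entry $a_0$ to put an element $r$ of $1+I$ into the left ideal, and $r$ is fixed \textit{before} the other entries are perturbed.

\begin{lemma}\label{key}
Let $A$ be unital, $n\ge1$, and let $a=(a_0,\dots,a_n)$ be self--adjoint and unimodular modulo $I$. Suppose that for every $r\in1+I$ with $0\le r\le1$ there are arbitrarily small $h_1,\dots,h_n\in I_\sa$ such that $(r,a_1+h_1,\dots,a_n+h_n)$ is unimodular. Then $a$ is $I$--approximable.
\end{lemma}

\begin{proof}
Take $L$ from Lemma \ref{pivot}(i) and put $E=1-La\in I$. Fix $C>\|L_0\|\,\|E\|\,\|L_0^{-1}\|$, and let $0<\ep<1/(16C)$. For $u\in I$ with $0\le u\le 1$ define
\[s=\min(1,2(1-u)),\qquad r=(1-2u)_+.\]
Then $r\in1+I$, $0\le r\le s\le1$, $rs=r$, and $\|sy\|\le2\|(1-u)y\|$ for all $y$. Taking $u$ far out in an approximate identity of $I$, we obtain
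\begin{equation}
\|sE\|<\frac\ep2,\qquad \|sL_0E^*\|\,\|L_0^{-1}\|<\frac14,\qquad \|L_0\|\,\|E\|\,\|L_0^{-1}\|<C.
\end{equation}
Apply the hypothesis to this $r$. Let $a'=(a_0,a_1+h_1,\dots,a_n+h_n)$ and $F=1-La'\in I$. We take the $h_j$ of norm less than $\ep$, and so small that (3) holds with $F$ in place of $E$. In particular $\|F\|<C$.

For $z\in A$ let $b(z)$ be obtained from $a'$ by adding
\[h_0(z)=L_0^{-1}zF+(L_0^{-1}zF)^*\in I_\sa\]
to the zeroth entry. Then $Lb(z)=1-F+zF+L_0F^*z^*(L_0^*)^{-1}$, and so
\[(1+z)Lb(z)=1+z-\Theta(z),\]
where
\[\Theta(z)=F-z^2F-(1+z)L_0F^*z^*(L_0^*)^{-1}.\]
Consider $z\mapsto s\Theta(z)$ on the ball $\|z\|\le\ep$. By (3) its constant term has norm less than $\ep/2$, its real--linear term has norm less than $1/4$, and each of its two quadratic terms has Lipschitz constant at most $2C\ep<1/8$. So it is a strict contraction of the ball into itself, and it has a fixed point $z$. Since $rs=r$, we have $rz=r\Theta(z)$, whence
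\[r(1+z)L\,b(z)=r.\]
The left ideal generated by $b(z)$ thus contains $r$ as well as $a_1+h_1,\dots,a_n+h_n$, and $b(z)$ is unimodular. Finally $\|h_0(z)\|\le2C\|L_0^{-1}\|\ep$, where $C$ and $L_0$ do not depend on $\ep$.
\end{proof}

\begin{thm}\label{main}
Let $I$ be a closed two--sided ideal of a $C^*$--algebra $A$.
\begin{itemize}
\item[(i)] If $\RR(I)\ne\RR(A/I)$, then $\RR(A)=\max(\RR(I),\RR(A/I))$.
\item[(ii)] If $\RR(I)=\RR(A/I)=n$, then $\RR(A)$ is $n$ or $n+1$.
\end{itemize}
\end{thm}

\begin{proof}
Since $\RR(A)\ge\max(\RR(I),\RR(A/I))$ by [H, Th\'eor\`eme 1.4], it is enough to prove (2). The first inequality is Proposition \ref{first}. For the second we show that $\RR(I)\le n-1$ implies $(P_n)$, by checking the hypothesis of Lemma \ref{key}. We may assume $I\neq A$.

Given $a$ and $r$, let
\[x_j=a_j-ra_jr+\delta_{j1}r^2,\qquad 1\le j\le n.\]
This is a self--adjoint $n$--tuple in $I^+$ with scalar part $(1,0,\dots,0)$. Approximate it by a self--adjoint unimodular $n$--tuple $x'$ in $I^+$. After multiplying $x'$ by a real $n\times n$ matrix near the identity, we may assume $h_j=x'_j-x_j\in I$. The left ideal generated by $r$ and the elements $a_j+h_j$ contains every $x_j'$, so it is $A$.
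\end{proof}

\begin{corr}\label{stable}
If $I$ is a stable ideal of $A$, then $\RR(A)\le\max(1,\RR(A/I))$.
\end{corr}

\begin{proof}
We check the hypothesis of Lemma \ref{key} for every $n\ge1$. There are isometries $s_k\in M(I)$ with $\|s_k^*y\|\to0$ for all $y\in I$. Given $r$ and $\ep>0$, put $e=1-r$, $x=s_ke\in I$, $h_1=\ep(x+x^*)$, and $h_j=0$ for $j>1$. Suppose a unit vector $\xi$ is annihilated by $r$ and by $a_1+h_1$. Then $e\xi=\xi$ and
\[0=x^*(a_1+h_1)\xi=x^*a_1e\,\xi+\ep\xi+\ep x^*x^*e\,\xi.\]
This is impossible for large $k$, because $\|x^*a_1e\|$ and $\|x^*e\|$ tend to $0$.
\end{proof}

To exclude the value $n+1$ for type $I$ ideals we use the following lemma.

\begin{lemma}\label{gap}
Let $A$ be unital, $\RR(I)\le n$, $p$ a projection in $I$, and $q=1-p$. If $a$ is a self--adjoint $(n+1)$--tuple whose compression $\beta=(qa_jq)$ is unimodular in $qAq$, then $a$ is $I$--approximable.
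\end{lemma}

\begin{proof}
By Lemma \ref{pivot}(ii), $\beta$ is the zeroth column of an invertible $Z\in\bM_{n+1}(qAq)$. Write the column $(qa_jp)$ as $Zw$ with $w\in(qIp)^{n+1}$. Congruence by the invertible element $1-w_0$ leaves $\beta$ unchanged and replaces $Zw$ by $Zw-\beta w_0=Z(0,w_1,\dots,w_n)$. It does not affect $I$--approximability, so we may assume $w_0=0$.

Approximate the tuple
\[x_j=pa_jp+w_j+w_j^*+\delta_{j0}q\]
by a self--adjoint unimodular tuple $x'$ in $I^+$. Then $qx_0'q$ is invertible in $qI^+q$, and $1-(qx_0'q)^{-1}qx_0'p$ is near $1$. After congruence by this element we have $qx_0'p=0$. Put $w_j'=qx_j'p$ and
\[a_j'=px_j'p+(Zw')_j+(Zw')_j^*+\beta_j.\]
The entries of $a'-a$ are in $I_\sa$ and are as small as we like.

Suppose $a_j'\xi=0$ for all $j$. The equations $qa_j'\xi=0$ say that
\[Z(q\xi,w_1'\xi,\dots,w_n'\xi)=0.\]
So $q\xi=0$ and $w_j'\xi=0$ for all $j$. Then $pa_j'\xi=0$ gives $px_j'p\xi=0$. Hence $x_j'\xi=0$ for all $j$, and $\xi=0$.
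\end{proof}

\begin{thm}\label{typeI}
If $I$ is a type $I$ ideal of an arbitrary $C^*$--algebra $A$, then
\[\RR(A)=\max(\RR(I),\RR(A/I)).\]
Also $\RR(I)=\sup_\alpha\RR(J_{\alpha+1}/J_\alpha)$ for any composition series $\{J_\alpha\}$ of $I$ with continuous trace quotients.
\end{thm}

\begin{proof}
First suppose that $I$ has continuous trace and $\RR(I)\le n$. Let $a$ be a self--adjoint $(n+1)$--tuple, unimodular modulo $I$. For $x\in\prim(I)$ take $K,c,p,q$ as in Lemma \ref{local}(i). In $A_K$ we have
\[\sum_j(qa_jq)^2=qa^*aq-\sum_jqa_jpa_jq\ge\frac c2\,q.\]
So every self--adjoint tuple near $a$ has unimodular compression to $qA_Kq$. Since $\RR(I_K)\le n$, all these tuples are $I_K$--approximable by Lemma \ref{gap}. By Lemma \ref{local}(ii), $(A,I)$ has $(P_n)$.

In general let $t=\sup_\alpha\RR(J_{\alpha+1}/J_\alpha)$, so that $t\le\RR(I)$. By the first paragraph and Lemma \ref{series}, $(A,I)$ has $(P_n)$ for every $n\ge t$. Hence $\RR(A)\le\max(t,\RR(A/I))$, which gives the formula. Taking for $A$ the unitization of $I$ gives $\RR(I)\le t$.
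\end{proof}

Lemma \ref{pivot}(ii) is false for tuples which are not self--adjoint. In the stable rank case we replace it by a dimension count.

\begin{lemma}\label{tsrlemma}
Let $J$ be a type $I$ ideal of $A$ with $\topdim(J)\le d<\infty$. If every irreducible representation of $J$ has dimension at least $d$, then $\tsr(A)\le\max(2,\tsr(A/J))$.
\end{lemma}

\begin{proof}
We may assume that $N=n+1=\max(2,\tsr(A/J))$ is finite. A simple quotient of $A$ is a quotient of $A/J$ or of $J$, and in the second case it is a matrix algebra. So it has finite stable rank. By [Ri, Proposition 6.5], a unital algebra containing two isometries with orthogonal ranges has infinite stable rank. Therefore no non--zero quotient of $A$ contains two such isometries.

By Lemma \ref{series} it is enough to prove $(P_n)$ for pairs $(B,I)=(A/J_\alpha,J_{\alpha+1}/J_\alpha)$ in which $I$ has continuous trace. Let $a\in B^N$ be unimodular modulo $I$, let $x\in\prim(I)$, and take $K,p,q$ as in Lemma \ref{local}(i). Let $Q\in\bM_N(B_K)$ be the range projection of $aq$, let $\mathcal H$ be the Hilbert space of $\pi_x$, and let $m$ be the rank of $\pi_x(p)$.

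We claim that $\pi_x(1-Q)$ has rank at least $m+d$. If $\dim\mathcal H=h<\infty$, the rank is $Nh-(h-m)\ge h+m\ge d+m$. If $\dim\mathcal H=\infty$ and the rank were finite, $\pi_x(a):\mathcal H\to\mathcal H^N$ would be Fredholm. Then $a$ would be an invertible $N\times1$ matrix over the non--zero algebra $\pi_x(B)/\bK(\mathcal H)$. The adjoints of the entries of its polar part would be $N$ isometries with orthogonal ranges, a contradiction.

Since $I$ has continuous trace, we can shrink $K$ so that $I_K$ contains a projection $e$ of rank one at each point. Thus $eI_Ke=C(K)$. Write $e_k=e\otimes1_k$. After shrinking $K$ again, there are a $1\times m$ matrix $u$ and an $N\times(m+d)$ matrix $w$ over $I_K$ with
\[u^*u=e_m,\qquad uu^*=p,\qquad w^*w=e_{m+d},\qquad Qw=0.\]
Indeed such matrices exist at $x$. Lift them so that $u=pue_m$ and $w=(1-Q)we_{m+d}$. The first three relations then hold approximately near $x$, and they hold exactly for the polar parts.

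Let $a'\in(B_K)^N$ be near $a$. Then $a'q$ is still bounded below on $q$, and its range projection $Q'$ is near $Q$. The polar part $w'$ of $(1-Q')w$ has entries in $I_K$ and satisfies $w'^*w'=e_{m+d}$ and $w'^*a'q=0$. Regard $w'^*a'u$ as a continuous function from $K$ to the complex $(m+d)\times m$ matrices. The non--injective matrices form a finite union of submanifolds of real codimension at least $2(d+1)$, and $\dim K\le d$. So by general position there are arbitrarily small functions $\mu$ such that $w'^*a'u+\mu$ is injective at every point, and hence left invertible. Put $a''=a'+w'\mu u^*$. Then
\[w'^*a''=(w'^*a'u+\mu)u^*.\]
If $a''\xi=0$, it follows that $p\xi=0$, then that $a'q\xi=0$, and so $\xi=0$. Thus $a'$ is $I_K$--approximable, and Lemma \ref{local}(ii) applies.
\end{proof}

\begin{thm}\label{tsrext}
If $I$ is a type $I$ ideal of an arbitrary $C^*$--algebra $A$ and $\topdim(I)<\infty$, then $\tsr(A)\le\max(2,\tsr(I),\tsr(A/I))$.
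\end{thm}

\begin{proof}
Let $d=\topdim(I)$, and let $J$ be the intersection of the kernels of the irreducible representations of $I$ of dimension at most $d$, with $J=I$ if there are none. Lemma \ref{tsrlemma} applies to $J$, and \ref{known}(c) applies to the ideal $I/J$ of $A/J$.
\end{proof}

\begin{thm}\label{formula}
Let $A$ be a type $I$ $C^*$--algebra with $d=\topdim(A)<\infty$, and let $d_k=d_k(A)$.
\begin{itemize}
\item[(i)] If $d=0$, then $\RR(A)=0$. If $d>0$, then
\[\RR(A)=\sup_k\max\Big(\Big\lceil\frac{d_k}{2k-1}\Big\rceil,1\Big).\]
\item[(ii)] If $\tsr(A)\ne1$, then
\[\tsr(A)=\sup_k\max\Big(\Big\lceil\frac{2k-1+d_k}{2k}\Big\rceil,2\Big).\]
\end{itemize}
\end{thm}

\begin{proof}
Applying \ref{known}(a) to the homogeneous subquotients gives $\RR(A)\ge\rho(A)$ and $\tsr(A)\ge\sigma(A)$. By \ref{known}(d), $\RR(A)=0$ exactly when $d=0$. By \ref{known}(b), every continuous trace subquotient of $A$ has real rank at most $\max(1,\rho(A))$. So Theorem \ref{typeI} completes the proof of (i). For (ii) define $J$ as in the previous proof, with $I=A$. Lemma \ref{tsrlemma} and \ref{known}(a) give $\tsr(A)\le\max(2,\tsr(A/J))\le\max(2,\sigma(A))$.
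\end{proof}

\begin{rmk}
(i) A $CCR$ algebra has stable rank one exactly when $d\le1$ [Br, Theorem 3.10]. For type $I$ algebras the dimensions cannot decide this. The Toeplitz algebra has stable rank two, but it has the same $d$ and $d_k$ as $C(S^1)$.

(ii) With $A=M(I)$, the proofs above give $\xrr(I)\le\RR(I)+1$ for all $I$, $\xrr(I)\le1$ for stable $I$, and $\xrr(I)\le\RR(I)$ when $I$ is type $I$. The inequality $\RR(I)\le\xrr(I)$ is in [T2, Proposition 3.11].
\end{rmk}

Question 2 of [Br, 3.16] asks whether $\RR(M(I))$ is at most one, or at least finite, for a reasonably large class of stable algebras $I$. Calculations for certain algebras of real rank zero are in [T3].

\begin{prop}\label{mult}
If $I$ is $\sigma$--unital and stable, then $\RR(M(I))\le2$.
\end{prop}

\begin{proof}
Choose isometries $s_k\in M(I)$ with $\sum s_ks_k^*=1$ and elements $f_k\in I_+$ with $\sum f_k^2=1$, both sums converging strictly. For any finite set $\mathcal F\subset M(I)$ and $\delta>0$ there are isometries $s,t\in M(I)$ with $\|t^*ys\|\le\delta$ for $y\in\mathcal F$. Indeed, since $\|s_k^*z\|\to0$ for $z\in I$, we can choose $\mu(1)<\nu(1)<\mu(2)<\cdots$ successively so that $\|f_ls_{\nu(l)}^*ys_{\mu(k)}f_k\|<2^{-k-l}\delta$ for all $k,l$ and $y\in\mathcal F$. Then take the strict sums $s=\sum s_{\mu(k)}f_k$ and $t=\sum s_{\nu(l)}f_l$.

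Let $(a_0,a_1,a_2)$ be self--adjoint and $\ep,\delta>0$. Let $R$ be the row $(-a_2(a_1+i\delta)^{-1},1)$, and put $(w_1^*,w_2^*)=(RR^*)^{-1/2}R$. Then $w_1^*w_1+w_2^*w_2=1$ and $\|w_1^*a_1+w_2^*a_2\|\le\delta$. Take $s,t$ as above for $\mathcal F=\{w_j^*,w_j^*a_0:j=1,2\}$, and put
\begin{gather*}
x=t(s_1s^*+s_2s^*a_0),\qquad b_0=a_0+\ep(s+s^*),\\
b_j=a_j+\ep(w_jx+x^*w_j^*)\quad(j=1,2).
\end{gather*}
Here $\|x\|\le1+\|a_0\|$ and $\|t^*w_j^*x^*\|\le2\delta$. Suppose a unit vector $\xi$ is annihilated by $b_0,b_1,b_2$. From $t^*(w_1^*b_1+w_2^*b_2)\xi=0$ we get $\|t^*x\xi\|\le\eta$, where $\eta=\delta/\ep+4\delta$. So $\|s^*\xi\|\le\eta$ and $\|s^*a_0\xi\|\le\eta$. Now
\[0=s^*b_0\xi=s^*a_0\xi+\ep\xi+\ep s^*s^*\xi\]
gives $\ep\le(1+\ep)\eta$. This is false when $\delta$ is small enough, and then $b$ is unimodular.
\end{proof}

\topic{Questions} We have not settled the following.
\begin{itemize}
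\item[1.] Can $2$ be replaced by $1$ in Proposition \ref{mult}?
\item[2.] Is the hypothesis $\topdim(I)<\infty$ needed in Theorem \ref{tsrext}?
\item[3.] Is $\tsr(A)\le\max(\tsr(I)+1,\tsr(A/I))$ for every extension?
\end{itemize}

\section{Extensions in Which the Rank Increases.}

Direct sums give the value $n$ in Theorem \ref{main}(ii). The following theorem gives the value $n+1$. The corresponding statements for $n=0$ are well known; see [T2, \S2] for real rank, and take the Toeplitz algebra for stable rank.

\begin{thm}\label{examples}
Let $n\ge1$.
\begin{itemize}
\item[(i)] There is a separable nuclear unital $C^*$--algebra $A$ with an ideal $I$ such that $A/I\cong C(S^n)$, $\RR(I)=\RR(A/I)=n$, and $\RR(A)=n+1$.
\item[(ii)] There is a separable nuclear unital $C^*$--algebra $A$ with an ideal $I$ such that $A/I\cong C(S^{2n+1})$, $\tsr(I)\le\tsr(A/I)=n+1$, and $\tsr(A)=n+2$.
\end{itemize}
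\end{thm}

\topic{The Construction}\label{constr}
Let $\bF=\bR$ in the real rank case and $\bF=\bC$ in the stable rank case. Let $D$ be the closed unit ball of $\bF^{n+1}$ and $S$ its boundary. We define closed manifolds $Y_i$ and Hermitian vector bundles $G_i$ on $Y_i$, starting with a point and the zero bundle. Pullbacks along coordinate projections are not shown in the notation.

Let $H_i=\theta\oplus G_i$, where $\theta$ is the trivial line bundle, and let $m_i$ be the rank of $H_i$. Choose $r_i$ so that $H_i$ embeds in the trivial bundle of rank $r_i$, and put
\[Y_{i+1}=Y_i\times(\bC P^{m_in})^{r_i},\qquad G_{i+1}=G_i\oplus(\bC^{m_i}\otimes\Lambda_i),\]
where $\Lambda_i$ is the direct sum of the hyperplane bundles of the $r_i$ new factors. On $\bC P^k$, the sum of $k$ copies of the hyperplane bundle has Euler number $1$, while the sum of $k+1$ copies has a nowhere vanishing section. Therefore:
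\begin{itemize}
\item[(a)] The rank of $G_i^{\oplus n}$ is $\dim_\bC Y_i$, and its top Chern number is $1$.
\item[(b)] Over $Y_{i+1}$, the bundle $\Lambda_i^{\oplus(m_in+1)}$ contains a trivial bundle of rank $r_i$, and hence a copy of $H_i$.
\end{itemize}

Let $A_i$ consist of the continuous sections $f$ of $\operatorname{End}(H_i)$ over $D\times Y_i$ which on $S\times Y_i$ have the form
\[f(x,y)=g(x)\oplus h(y),\]
with $g\in C(S)$ and $h$ a section of $\operatorname{End}(G_i)$ over $Y_i$. The map $f\mapsto g$ is a homomorphism onto $C(S)$. Let $I_i$ be its kernel.

Choose points $t_k\in D\times Y_k$ so that, for every $i$, the projections of the $t_k$, $k\ge i$, are dense in $D\times Y_i$. Identify the fiber of $H_i$ at $t_i$ with $\bC^{m_i}$, and embed $A_i$ in $A_{i+1}$ by
\[f\mapsto f\oplus(f(t_i)\otimes1_{\Lambda_i}).\]
These embeddings are unital and compatible with the maps onto $C(S)$. Let $A$ and $I$ be the direct limits of the $A_i$ and the $I_i$. Then $A$ is separable, nuclear, and unital, and $A/I\cong C(S)$.

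\begin{lemma}\label{upper}
The unimodular tuples are dense among the admissible $(n+1)$--tuples in $I^+$.
\end{lemma}

\begin{proof}
It is enough to approximate a tuple $a$ in some $I_i^+$ whose scalar part is non--zero. Multiplying by an invertible matrix over $\bF$, we may assume that the scalar part is $(1,0,\dots,0)$. If $a$ is not unimodular, it has a null vector at some point of $D\times Y_i$. Let $\ep>0$. By the choice of the $t_k$ we may increase $i$ so that $\|a(t_i)\omega\|<\ep$ for some unit vector $\omega\in\bC^{m_i}$.

The image of $a$ in $A_{i+1}$ is $a\oplus(\mu\otimes1)$ with $\mu=a(t_i)$. Changes in $\mu$ give perturbations from $I_{i+1}$. In the real rank case, a change of size $O(\ep)$ arranges that every $\mu_j$ is supported on $\omega^\perp$ and that $\mu_0$ is invertible there. In the stable rank case, such a change arranges that the column $\mu$ has kernel exactly $\bC\omega$. Then there is an invertible matrix $T$ with $T\mu=(1_{\omega^\perp},0,\dots,0)$, and we multiply the whole tuple on the left by the invertible matrix $1\oplus(T\otimes1)$ over $I_{i+1}^+$.

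Let $p,z,q$ be the projections of $H_{i+1}$ onto $H_i$, $\omega\otimes\Lambda_i$, and $\omega^\perp\otimes\Lambda_i$. In both cases it now suffices to show that $a\oplus0\oplus\beta$ is a limit of admissible unimodular tuples in $I_{i+1}^+$, where $\beta$ is an admissible tuple in $qI_{i+1}q$ with $\beta_0$ invertible.

Choose $e\in(I_i)_+$ with $\operatorname{Re}a_0+e\ge1$ in $I_i^+$, so that $a_0+e$ is invertible on $H_i$. By \ref{constr}(b) there is an isometric bundle map, defined over $Y_{i+1}$, from $H_i$ into
\[(\omega\otimes\Lambda_i)^{\oplus(n+1)}\oplus(\omega^\perp\otimes\Lambda_i)^{\oplus n}\cong\Lambda_i^{\oplus(m_in+1)}.\]
Multiply it on the right by $e^{1/2}$ and call the components $v_0,\dots,v_n$ and $w_1,\dots,w_n$. On $S\times Y_{i+1}$ they are independent of the first variable, vanish on $\theta$, and have range in $G_{i+1}$. So $v_j\in zI_{i+1}p$ and $w_j\in qI_{i+1}p$. Also $\sum v_j^*v_j+\sum w_j^*w_j=e$ on $H_i$. Put $w_0=0$, and for $s>0$ let
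\[b_j=(a_j\oplus0\oplus\beta_j)+s(v_j+v_j^*+w_j+w_j^*)-\delta_{j0}s^2z.\]

Suppose that at some point all the $b_j$ annihilate a vector with components $\xi,\eta,\zeta$ in the ranges of $p,z,q$. The $q$--components of these equations are $\beta_j\zeta+sw_j\xi=0$. Taking $j=0$ gives $\zeta=0$, and then $w_j\xi=0$ for all $j$. The $z$--components give $v_0\xi=s\eta$ and $v_j\xi=0$ for $j\ge1$. So the $p$--component of the zeroth equation is
\[0=a_0\xi+sv_0^*\eta=(a_0+v_0^*v_0)\xi=(a_0+e)\xi.\]
Hence $\xi=0$ and $\eta=0$. Thus $b$ is unimodular for every $s>0$, and we let $s\to0$.
\end{proof}

\begin{lemma}\label{lower}
The unimodular tuples are not dense among the admissible $(n+1)$--tuples in $A$.
\end{lemma}

\begin{proof}
Otherwise there is an admissible unimodular tuple $b$ in some $A_i$, $i\ge2$, whose distance from the image of the coordinate tuple of $A_1=C(D)$ is less than $1$. We drop the index $i$. On $S\times Y$ we have $b=g\oplus h$, where $|g(x)-x|<1$ and $h:G\to G^{\oplus(n+1)}$ is injective on each fiber. Let $h'$ be a smooth admissible tuple close to $h$, and put $b'(x,y)=x\oplus h'(y)$ on all of $D\times Y$. Over $S\times Y$ the line segment from $b$ to $b'$ consists of fiberwise injective admissible tuples.

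Let $P$ be the closed manifold of complex lines in the fibers of $H$. Define a real vector bundle $E$ on $P$ as follows. Its fiber at a line $l\subset H_y$ consists of the $(n+1)$--tuples of complex linear maps $T_j:l\to H_y$, subject in the real rank case to $\langle T_j\xi,\xi\rangle\in\bR$ for $\xi\in l$. By restriction to lines, $b$ and $b'$ give sections $\phi$ and $\phi'$ of $E$ over $D\times P$. The section $\phi$ vanishes nowhere, and on the boundary $S\times P$ it is homotopic to $\phi'$ through nowhere vanishing sections.

Let $U\subset P$ be the open set of lines spanned by vectors $(1,\gamma)$, $\gamma\in G_y$. Over $U$ we identify $E$ with $\bF^{n+1}\oplus G^{\oplus(n+1)}$ by evaluating the $T_j$ at $(1,\gamma)$. In the real rank case we keep only the real parts of the $\theta$--components, since their imaginary parts are determined by the $G$--components. If $k$ is the rank of $G$, then $\dim_\bR Y=2nk$, and so
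\[\operatorname{rank}_\bR E=\dim_\bR D+2(n+1)k=\dim_\bR(D\times P).\]
Consequently the number of zeros modulo $2$ of a section transverse to zero depends only on the homotopy class of its nowhere vanishing boundary values. Because of $\phi$, any such section which agrees with $\phi'$ on $S\times P$ has an even number of zeros.

Now $\phi'$ has no zeros outside $D\times U$, and on $D\times U$ it is $(x,h'(y)\gamma)$. Let $F$ be the orthogonal complement of $h'G$ in $G^{\oplus(n+1)}$. Since $F\oplus G\cong G^{\oplus(n+1)}$, the bundle $F$ has the same rank and Chern classes as $G^{\oplus n}$. By \ref{constr}(a), a smooth section $\tau$ of $F$ transverse to zero has an odd number of zeros. Let $\chi$ be a smooth function with compact support in $(D\setminus S)\times U$ which equals $1$ near $\{x=0,\gamma=0\}$. Modify $\phi'$ on $D\times U$ to
\[\big(x,\ h'(y)\gamma+\chi\,\tau(y)\big).\]
The new section agrees with $\phi'$ on $S\times P$. It vanishes exactly where $x=0$, $\gamma=0$, and $\tau(y)=0$. Near these points it is $(x,h'\gamma,\tau)$ in the decomposition $\bF^{n+1}\oplus h'G\oplus F$, so it is transverse to zero. It has an odd number of zeros, a contradiction.
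\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
In the real rank case $\RR(A/I)=\dim S^n=n$ by [BP1]. Lemmas \ref{upper} and \ref{lower} give $\RR(I)\le n<\RR(A)$. By Theorem \ref{main}, $\RR(I)=n$ and $\RR(A)=n+1$.

In the stable rank case $\tsr(A/I)=\lfloor(2n+1)/2\rfloor+1=n+1$ by [Ri]. The lemmas give $\tsr(I)\le n+1<\tsr(A)$. Rieffel's inequality $\tsr(A)\le\max(\tsr(I),\tsr(A/I)+1)$ then gives $\tsr(A)=n+2$.
\end{proof}

\end{document}
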